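\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\rk}{rk}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CK}{\omega_1^{\mathrm{CK}}}
\newcommand{\lm}{{\vdash}}
\newcommand{\rmk}{{\dashv}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}

\begin{document}

\title[The length of the lower central series]{The length of the lower central series for one-relator groups and finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely presented group, and continue its lower central series transfinitely until it becomes constant. We construct a one-relator group for which this takes more than $\omega^2$ steps. We also show that the greatest possible length for a finitely presented group is exactly the Church--Kleene ordinal $\CK$.
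\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group. Its lower central series is defined for all ordinals $\alpha\geq 1$ by
\[ \gamma_1(G)=G,\qquad \gamma_{\alpha+1}(G)=[\gamma_\alpha(G),G],\qquad
\gamma_\lambda(G)=\bigcap_{\alpha<\lambda}\gamma_\alpha(G)\ \mbox{ for a limit ordinal $\lambda$}.\]
The \emph{length} of the series is the least $\alpha$ with $\gamma_\alpha(G)=\gamma_{\alpha+1}(G)$. For a non-abelian free group it is $\omega$.

\medskip

The finite terms of this series give homology cobordism invariants of manifolds and concordance invariants of links, through a theorem of Stallings \cite{St}. The search for transfinite versions of these invariants leads to the question of how long the series can be when $G$ is finitely presented.

\medskip

Levine \cite{Le} gave finitely presented groups of length greater than $\omega$, and Cochran and Orr \cite{CO} gave $3$-manifold groups of length at least $\omega\cdot 2$. Baumslag \cite{Ba} asked whether a one-relator group can have length greater than $\omega$. Mikhailov \cite{Mi} answered this with an example of length $\omega^2$. His group is an extension of a free group of rank two by $\Z$, and by \cite{BBN} no such extension has greater length. These works leave open whether $\omega^2$ can be exceeded, either by a one-relator group or by a finitely presented group at all. We know of no earlier example of either kind.

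\medskip

Our starting point is the paper \cite{DG} of Dekimpe and Gon\c{c}alves on twisted conjugacy. The eigenvalues of an automorphism on the lower central factors of a free group are products of its eigenvalues on the abelianization. They control all these products at once by means of a Pisot polynomial, in which one root is distinguished from the others, together with the transitivity of the Galois group. (In rank two their polynomial is $T^2-3T-1$, which is also the one in Mikhailov's example.) We use a $3$-adic version of this argument to construct our one-relator group. A second construction in \cite{DG}, which turns prescribed elements into twisted commutators, resembles one step in the construction of our finitely presented group.

\bigskip

We write $G^{(k)}$ for the terms of the derived series, $G'=G^{(1)}$, and $H_i(G)$ for integral homology. The ordinal $\omega\cdot k$ is written $\omega k$, and $\CK$ is the least ordinal that is not computable. Homomorphisms map $\gamma_\alpha$ into $\gamma_\alpha$. The three subgroup lemma gives $[\gamma_\alpha(G),\gamma_n(G)]\subseteq\gamma_{\alpha+n}(G)$ for finite $n$, and hence
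\begin{equation}\label{three}
[\gamma_\alpha(G),\gamma_\omega(G)]\subseteq \gamma_{\alpha+\omega}(G).
\end{equation}
If $H_2(G)=0$ and $K\subseteq G'$ is normal in $G$, the five-term exact sequence gives a natural isomorphism
\begin{equation}\label{five}
H_2(G/K)\cong K/[K,G].
\end{equation}
For a semidirect product $H\rtimes\langle t\rangle$ with $t$ of infinite order we have the Wang sequence
\begin{equation}\label{wang}
0\to H_2(H)/(t-1)H_2(H)\to H_2(H\rtimes\langle t\rangle)\to \ker\big(t-1: H_1(H)\to H_1(H)\big)\to 0.
\end{equation}

Throughout, $F$ is the free group on $x$ and $t$. The normal closure $X$ of $x$ is free on the elements $x_i=t^ixt^{-i}$, $i\in\Z$, and
\[\Delta:X\to \Z[T^{\pm1}],\qquad \Delta(x_i)=T^i,\]
is its abelianization map. A \emph{monic word of degree $d\geq1$} is a word $r$ in $x_0,\ldots,x_d$ in which each of $x_0$ and $x_d$ occurs exactly once, with exponent $\pm1$. For such a word, Tietze transformations show that
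\[ \langle x,t\mid r\rangle = X_r\rtimes\langle t\rangle,\]
where $X_r$ is free on $x_0,\ldots,x_{d-1}$. The abelianization of $X_r$ is $\Z[T^{\pm1}]/(\Delta(r))$, with $t$ acting as $T$.

In this paper we show that a torsion-free one-relator group can have length greater than $\omega^2$ (Theorem~\ref{onerelator}). For finitely presented groups we find the sharp bound: the length is at most $\CK$, and this value is attained (Theorem~\ref{fp}).

\section{Free-by-cyclic groups and their products}

In this section we construct a group $\Gamma$ with $H_2(\Gamma)=0$ whose lower central series reaches the trivial group at stage $\omega^2$, and which contains a free subgroup that is exhausted only slowly. The first two lemmas follow the method of \cite{Mi}; see also \cite{BBN}.

\medskip

Call a polynomial $h\in\Z[T]$ \emph{admissible} if, for every product $\mu$ of one or more roots of $h$ (repetitions allowed), $\mu-1$ is not a unit in the ring of all algebraic integers.

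\begin{lemma}\label{descent}
Let $r$ be a monic word with $\Delta(r)$ admissible, and let $G=\langle x,t\mid r\rangle$. Then $\gamma_{\omega^2}(G)=1$.
\end{lemma}
\begin{proof}
The group $L_k=\gamma_k(X_r)/\gamma_{k+1}(X_r)$ is free abelian of finite rank, and $X_r$ acts trivially on it. It is a quotient of $L_1^{\otimes k}$, so the eigenvalues of $t$ on $L_k$ are $k$-fold products of roots of $\Delta(r)$.

Let $M=\bigcap_n (t-1)^nL_k$. By Krull's intersection theorem, $(t-1)M=M$. If $M\neq0$, then $t-1$ has determinant $\pm1$ on $M$, so its eigenvalues on $M$ are units. This contradicts admissibility, and so $M=0$.

Suppose that $\gamma_\alpha(G)\subseteq\gamma_k(X_r)$. Then $\gamma_{\alpha+n}(G)$ maps into $(t-1)^nL_k$ for every $n$, and therefore $\gamma_{\alpha+\omega}(G)\subseteq\gamma_{k+1}(X_r)$. Starting from $\gamma_2(G)\subseteq X_r$, we obtain $\gamma_{\omega k}(G)\subseteq\gamma_{k+1}(X_r)$ for all $k\geq 1$. The lemma follows because free groups are residually nilpotent.
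\end{proof}

\begin{lemma}\label{slow}
Let $r$ be a monic word, $h=\Delta(r)$ and $G=\langle x,t\mid r\rangle$. Suppose that $h(1)\neq0$ and that $h(1)$ is coprime to the derivative $h'(1)$. Then $X_r^{(k)}\subseteq\gamma_{\omega k}(G)$ for all $k\geq1$.
\end{lemma}
\begin{proof}
Let $Y$ be the image of $X_r$ in a nilpotent quotient of $G$. Then $Y/Y'$ is a quotient of $\Z[T]/(h,(T-1)^n)$ for some $n$, and this group is finite since $h(1)\neq0$. Modulo any prime $p$, the multiplicity of $1$ as a root of $h$ is at most one. Hence $(Y/Y')\otimes\F_p$ has dimension at most one, and $Y/Y'$ is cyclic. As $Y$ is nilpotent, it is cyclic too. Thus $X_r'\subseteq\gamma_\omega(G)$, and the general case follows by induction from \eqref{three}.
\end{proof}

We want to combine two such groups without creating any second homology. The following proposition provides the polynomials that we need.

\begin{proposition}\label{keyprop}
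Let $f=T^5+2T^3+T^2-1$ and $f^*=-T^5f(T^{-1})=T^5-T^3-2T^2-1$. Then $f$ is admissible, $f(1)=3$ and $f'(1)=13$. Moreover, there is a monic polynomial $C\in\Z[T]$ of degree $52$ with $C(0)=1$ such that
\[ g=T^{31}+ff^*C\]
is admissible.
\end{proposition}

The next lemma takes the place of the Pisot condition in \cite{DG}. Here the distinguished root is the only one that is $3$-adically close to $1$.

\begin{lemma}\label{roots}
Let $h\in\Z[T]$ be monic and irreducible of odd degree $d$, with $h\equiv(T-1)(T+1)^{d-1}$ modulo $3$. Then $h$ is admissible.
\end{lemma}
\begin{proof}
Fix a prime $\mathfrak p$ above $3$ in the splitting field of $h$. Number the roots so that $\theta_1\equiv1$ and $\theta_2\equiv\cdots\equiv\theta_d\equiv-1$ modulo $\mathfrak p$. Let $\mu=\theta_1^{n_1}\cdots\theta_d^{n_d}$ and $n=n_1+\cdots+n_d$.

There is an index $k$ with $n_k\equiv n$ modulo $2$, since otherwise $n\equiv d(n+1)\equiv n+1$. By irreducibility, some element $\sigma$ of the Galois group sends $\theta_k$ to $\theta_1$. Then
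\[ \sigma(\mu)\equiv(-1)^{n-n_k}=1 \pmod{\mathfrak p},\]
so $\mu-1$ is not a unit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{keyprop}]
Modulo $2$, the polynomials $f$ and $f^*$ reduce to the distinct irreducible polynomials $T^5+T^2+1$ and $T^5+T^3+1$. In particular $f$ is irreducible. Also
\[ (T-1)(T+1)^4=T^5+3T^4+2T^3-2T^2-3T-1\equiv f \pmod 3,\]
so $f$ is admissible by Lemma~\ref{roots}.

The ring $\F_2[T]/(ff^*)$ is a product of two fields of order $32$, in which $T$ and $T+1$ are non-zero. So $ff^*$ divides $(T+1)^{62}-T^{31}$ modulo $2$. Lift the quotient to a monic polynomial $C$ of degree $52$ with $C(0)=1$. Then $g\equiv(T+1)^{62}$ modulo $2$. All roots of $g$, and hence all their products, are congruent to $1$ modulo any prime above $2$. Thus $g$ is admissible.
\end{proof}

We fix these $f$ and $g$ and put $m=g(1)$. Note that $m\equiv1$ modulo $3$.

\begin{theorem}\label{gamma}
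Let $a$ and $b$ be monic words with $\Delta(a)=f$ and $\Delta(b)=g$, and let
\[\Gamma=(X_a\times X_b)\rtimes\langle t\rangle,\]
with $t$ acting diagonally. Then
\begin{enumerate}
\item $H_1(\Gamma)\cong\Z\oplus\Z/3m\Z$ and $H_2(\Gamma)=0$;
\item $\gamma_{\omega^2}(\Gamma)=1$;
\item $X_a^{(k)}\subseteq\gamma_{\omega k}(\Gamma)$ for all $k\geq1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $V_a$ and $V_b$ be the abelianizations of $X_a$ and $X_b$. Their groups of $t$-coinvariants are cyclic of the coprime orders $3$ and $|m|$, which gives $H_1(\Gamma)$. Since $f(1)g(1)\neq0$, the map $t-1$ is injective on $V_a\oplus V_b$. We have $H_2(X_a\times X_b)=V_a\otimes V_b$, so \eqref{wang} gives
\[ H_2(\Gamma)\cong (V_a\otimes V_b)/(t-1)(V_a\otimes V_b)\cong\Z[T^{\pm1}]/(f^*,g).\]
This is zero because $g\equiv T^{31}$ modulo $f^*$.

The group $\Gamma$ embeds in $\langle x,t\mid a\rangle\times\langle x,t\mid b\rangle$, so (2) follows from Lemma~\ref{descent}. It contains $X_a\rtimes\langle t\rangle$, so (3) follows from Lemma~\ref{slow}.
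\end{proof}

\section{One-relator groups}

Mikhailov's example has length $\omega^2$. In {\bf Theorem~\ref{onerelator}} we go beyond it:

\medskip

{\bf Theorem:} There is a torsion-free group $G=\langle x,t\mid w\rangle$ with $\gamma_{\omega^2}(G)\neq\gamma_{\omega^2+1}(G)$.

\medskip

The group $G$ will map to $\Gamma$, and its image will be a fibre product over a perfect group. By Theorem~\ref{gamma}(3), the lower central series cannot distinguish this image from $\Gamma$ before stage $\omega^2$. The image will, however, have non-zero second homology. The use of fibre products over groups with trivial $H_1$ and $H_2$ goes back to Platonov and Tavgen \cite{PT}; see \cite{BR} for applications to nilpotent quotients.

\begin{proposition}\label{words}
There are monic words $a$ and $b$ with $\Delta(a)=f$ and $\Delta(b)=g$ whose normal closures $R_a$ and $R_b$ in $F$ have the following properties.
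\begin{enumerate}
\item The group $\Phi=X/R_aR_b$ satisfies $H_1(\Phi)=H_2(\Phi)=0$.
\item $H_2(F/(R_a\cap R_b))\neq0$.
\end{enumerate}
\end{proposition}

Property (2) will be detected in a finite group, which we describe first. Let $W\subseteq\F_7^5$ be the space of vectors with coordinate sum zero. It is an absolutely irreducible module for the alternating group $A_5$, and the standard bilinear form is invariant and non-degenerate on it. Let $N=W\times W\times\F_7$, with product
\[ (u,v,c)(u',v',c')=(u+u',\,v+v',\,c+c'+\langle u,v'\rangle),\]
and let $\Theta=N\rtimes A_5$. The subgroups
\[ A=\{(u,0,c)\},\qquad B=\{(0,v,c)\},\qquad Z=\{(0,0,c)\}\]
are normal in $\Theta$. The subgroup $Z$ is central, and $A\cap B=[A,B]=N'=Z$. Moreover $[N,\Theta]=N$, so $\Theta$ is perfect.

Choose a basis $e,e'$ of the two-dimensional subspace of $W$ fixed by $(1\,2\,3)$, and put $n=(e,e',0)$. Define $\pi:F\to\Theta$ by
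\[ \pi(x)=(1\,2\,3)\,n,\qquad \pi(t)=(1\,2\,3\,4\,5).\]

\begin{lemma}\label{finite}
The $A_5$-conjugates of $n$ generate $N$, and $H=\langle x_1,x_2,x_3\rangle$ satisfies $\pi(H)=\Theta$.
\end{lemma}
\begin{proof}
The module $N/Z=W\oplus W$ is semisimple. By Schur's lemma, its proper submodules have the form $\{(\lambda u,\lambda' u):u\in W\}$ with $\lambda,\lambda'\in\F_7$. None of them contains $(e,e')$. So the conjugates of $n$ generate $N$ modulo $Z=N'$, and hence they generate the nilpotent group $N$.

The two factors of $\pi(x)$ commute and have orders $3$ and $7$, so both are powers of $\pi(x)$. It follows that $\pi(H)$ contains an $A_5$-conjugate of $n$ and the cycles $(2\,3\,4)$, $(3\,4\,5)$ and $(4\,5\,1)$. These cycles generate $A_5$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{words}]
For $r\in X$, let $[r,H]$ be the subgroup generated by the commutators $[r,h]$ with $h\in H$. Its elements lie in the normal closure of $r$, are killed by $\Delta$, and involve only $x_1,x_2,x_3$ and the letters of $r$. By Lemma~\ref{finite}, $\pi([r,H])=[M,\Theta]$, where $M$ is the normal closure of $\pi(r)$.

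Since $\Theta$ is perfect, there is a $c\in H'$ such that $\rho=x_2c$ satisfies $\pi(\rho)=n$. Put $\rho_i=t^{i-2}\rho\, t^{2-i}$. This is a word in $x_{i-1},x_i,x_{i+1}$ with $\Delta(\rho_i)=T^i$.

\medskip

Let
\[ a=x_5\,(\rho_3^2\,\rho_2\,c_1)\,x_0^{-1},\qquad c_1\in[\rho,H].\]
The word in brackets involves only $x_1,\ldots,x_4$. So $a$ is monic of degree $5$, and $\Delta(a)=f$. As $\pi([\rho,H])=N$, we can choose $c_1$ so that the word in brackets maps to $(e,0,0)$. Since $\pi(x_5)=\pi(x_0)$, we then have $\pi(a)\in A\setminus Z$.

Next write $f^*C=T^{57}+d_{56}T^{56}+\cdots+d_1T-1$ and $a_i=t^iat^{-i}$. Let
\[ b=a_{57}\,\big(a_{56}^{d_{56}}\cdots a_1^{d_1}\,\rho_{31}\,c_2\big)\,a_0^{-1},\qquad c_2\in[a_1,H].\]
The word in brackets involves only $x_1,\ldots,x_{61}$. So $b$ is monic of degree $62$, and $\Delta(b)=ff^*C+T^{31}=g$. All factors of $b$ other than $\rho_{31}$ map into $A$. Hence $\pi(b)$ lies in $N$ and has non-zero second coordinate. As $\pi([a_1,H])$ maps onto $A/Z$, we can choose $c_2$ so that the first coordinate vanishes. Then $\pi(b)\in B\setminus Z$.

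\medskip

We now check the two properties. Modulo $R_a$ we have $b=\rho_{31}$, and modulo the normal closure of $\rho$ we have $a=x_5x_0^{-1}$. Thus $R_aR_b$ is the normal closure of $\rho$ and $x_5x_0^{-1}$, and
\[ \Phi=\langle x_0,\ldots,x_4\mid \rho_0,\ldots,\rho_4\rangle\qquad\mbox{(indices modulo $5$)}.\]
The matrix of exponent sums is the identity, so the presentation complex is acyclic. This proves (1).

Let $R=R_a\cap R_b$. By irreducibility of $W$, we have $\pi(R_a)Z=A$ and $\pi(R_b)Z=B$. So $\pi(R)\subseteq Z$, which gives $\pi([R,F])=1$. On the other hand, $[R_a,R_b]\subseteq R\cap F'$ and $\pi([R_a,R_b])=[A,B]\neq1$. By Hopf's formula, $H_2(F/R)=(R\cap F')/[R,F]\neq0$.
\end{proof}

\begin{theorem}\label{onerelator}
There is a torsion-free one-relator group $G=\langle x,t\mid w\rangle$ whose lower central series has length greater than $\omega^2$.
\end{theorem}
\begin{proof}
Take $a$ and $b$ from Proposition~\ref{words}, and let $\Gamma$ be as in Theorem~\ref{gamma}. The homomorphism $F\to\Gamma$ given by $x\mapsto(x_0,x_0)$ and $t\mapsto t$ has kernel $R=R_a\cap R_b$. Let $Q\cong F/R$ be its image.

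We first find the relator. By \eqref{wang}, the group $F/R_aR_b=\Phi\rtimes\langle t\rangle$ has trivial second homology. Hopf's formula therefore gives
\[ R_aR_b\cap F'=[R_a,F][R_b,F].\]
The words $a$ and $b$ have exponent sums $3$ and $m$ in $x$, and $0$ in $t$. So $a^mb^{-3}=c_ac_b$ for some $c_a\in[R_a,F]$ and $c_b\in[R_b,F]$. Put
\[ w=c_a^{-1}a^m=c_b\,b^3\in R,\qquad G=\langle x,t\mid w\rangle,\]
and let $p:G\to\Gamma$ be the induced map. The exponent sums of $w$ are $3m\neq0$ in $x$ and $0$ in $t$. Hence $H_1(G)\cong\Z\oplus\Z/3m\Z$ and $H_2(G)=0$.

\medskip

Next we show that
\begin{equation}\label{dense}
Q\,\gamma_\alpha(\Gamma)=\Gamma\qquad\mbox{for all }\alpha<\omega^2.
\end{equation}
The image of $R_b$ in $\Gamma$ is a normal subgroup $N_a$ of $X_a$, with $N_a\subseteq Q$ and $X_a/N_a=\Phi$. As $\Phi$ is perfect, $N_aX_a^{(k)}=X_a$ for every $k$. Also $Q$ maps onto $\Gamma/X_a$. Thus $QX_a^{(k)}=\Gamma$, and \eqref{dense} follows from Theorem~\ref{gamma}(3).

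\medskip

We claim that
\begin{equation}\label{same}
\gamma_\alpha(G)=p^{-1}(\gamma_\alpha(\Gamma))\qquad\mbox{for all }2\leq\alpha\leq\omega^2,
\end{equation}
and we prove this by Stallings' induction \cite{St}. By \eqref{dense}, the map $H_1(G)\to H_1(\Gamma)$ is onto. These are isomorphic finitely generated abelian groups, so the map is an isomorphism. This is the case $\alpha=2$. At limit ordinals the claim follows by taking intersections.

Suppose that it holds for some $\alpha<\omega^2$. By \eqref{dense}, $p$ induces an isomorphism $G/\gamma_\alpha(G)\to\Gamma/\gamma_\alpha(\Gamma)$. Since $H_2(G)=H_2(\Gamma)=0$, it follows from \eqref{five} that $p$ also induces an isomorphism
\[ \gamma_\alpha(G)/\gamma_{\alpha+1}(G)\to\gamma_\alpha(\Gamma)/\gamma_{\alpha+1}(\Gamma).\]
This gives the claim for $\alpha+1$.

\medskip

By \eqref{same} and Theorem~\ref{gamma}(2), we have $\gamma_{\omega^2}(G)=\ker p$. A last application of \eqref{five}, together with Proposition~\ref{words}(2), yields
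\[ \gamma_{\omega^2}(G)/\gamma_{\omega^2+1}(G)\cong H_2(Q)\neq0 .\]

Finally, suppose that $w=v^k$ with $k\geq1$. As $\Gamma$ is torsion-free, $v$ is trivial in $\Gamma$, and hence in $H_1(G)\cong H_1(\Gamma)$. Its exponent sum in $x$ is therefore a multiple of $3m$, which forces $k=1$. A one-relator group whose relator is not a proper power is torsion-free \cite[Section 4.4]{MKS}.
\end{proof}

\begin{remark}
We have not determined the exact length for this group, and we do not know the supremum of the lengths of one-relator groups.
\end{remark}

\section{Finitely presented groups}

With finitely many relators in place of one, we can say exactly how long the series can be.

In \cite{DG}, an automorphism $\varphi(x_i)=\theta(x_i)x_i$ of a free group of infinite rank is used to write each $\theta(x_i)$ as $\varphi(x_i)x_i^{-1}$. In the mapping torus, $\theta(x_i)$ then lies at least one step deeper in the lower central series than $x_i$. There $\theta$ is surjective. A similar role is played below by the map $\theta$ which sends a node of a well-founded tree to its parent, so that the root sinks at least as deep as the rank of the tree. To get a finite presentation, we let a machine inside a monoid compute $\theta$.

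\medskip

Let $S$ be a monoid given by relations whose two sides are non-empty words. Define a descending chain of two-sided ideals of $S$ by
\[ S_1=S\setminus\{1\},\qquad S_{\alpha+1}=S_1S_\alpha\cup S_\alpha S_1,\qquad S_\lambda=\bigcap_{\alpha<\lambda}S_\alpha ,\]
and let $S_\infty$ be its final value, which may be empty.

\begin{proposition}\label{monoid}
Let $\theta$ be a partial computable function from $\N$ to $\N$. There is a finitely presented monoid $S$ of this kind, with elements $\tau,z_0,z_1,\ldots\in S_1$, such that
\begin{enumerate}
\item $z_i\tau=z_{\theta(i)}$ whenever $\theta(i)$ is defined;
\item if $z_j\in S_\infty$, then $z_i\in S_\infty$ for some $i$ with $\theta(i)=j$.
\end{enumerate}
\end{proposition}

The proof is given in the appendix.

To pass to groups, recall that the Steinberg group $\St_4(\Lambda)$ of a ring $\Lambda$ is generated by symbols $e_{ij}(r)$, with $1\leq i\neq j\leq4$ and $r\in\Lambda$. They are additive in $r$, and satisfy $[e_{ik}(r),e_{kj}(s)]=e_{ij}(rs)$ for distinct $i,j,k$, and $[e_{ij}(r),e_{kl}(s)]=1$ for $j\neq k$ and $i\neq l$. Sending them to elementary matrices defines a homomorphism to $\GL_4(\Lambda)$. Krsti\'c and McCool \cite[Theorem 3]{KM} proved that $\St_4(\Lambda)$ is finitely presented whenever $\Lambda$ is a finitely presented ring.

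\begin{lemma}\label{steinberg}
For every finitely presented monoid $S$ as above, there are a finitely presented group $E$ and elements $e_{12}(s)\in E$, for $s\in S_1$, such that for all $\alpha\geq1$
\[ e_{12}(s)\in\gamma_\alpha(E)\ \Leftrightarrow\ s\in S_\alpha .\]
\end{lemma}
\begin{proof}
Let $\Lambda=\F_2[S]$, and let $I_\alpha$ be the linear span of $S_\alpha$. These are two-sided ideals, with $\Lambda/I_1=\F_2$, $I_{\alpha+1}=I_1I_\alpha+I_\alpha I_1$ and $I_\lambda=\bigcap_{\alpha<\lambda}I_\alpha$. Let $E$ be the kernel of $\St_4(\Lambda)\to\GL_4(\Lambda/I_1)$. It has finite index, so it is finitely presented.

We have $e_{ij}(s)\in\gamma_\alpha(E)$ for all $s\in S_\alpha$ and all $i\neq j$, by induction on $\alpha$. The successor step is the relation $e_{ij}(ss')=[e_{ik}(s),e_{kj}(s')]$, and the limit step is immediate.

Conversely, a matrix congruent to $1$ modulo $I_\alpha$ and a matrix congruent to $1$ modulo $I_1$ commute modulo $I_{\alpha+1}$. By induction, $\gamma_\alpha(E)$ has trivial image in $\GL_4(\Lambda/I_\alpha)$. So $e_{12}(s)\in\gamma_\alpha(E)$ implies $s\in I_\alpha$, and hence $s\in S_\alpha$.
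\end{proof}

We use two standard facts from computability theory. The first is that $\CK$ is the supremum of the ranks of the computable well-founded trees of finite sequences of natural numbers. Here the rank of a node is $\rk(\sigma)=\sup(\rk(\sigma')+1)$, taken over its children $\sigma'$, and the rank of a tree is that of its root.

The second is a theorem of Spector \cite{Sp}. Let $O$ be a monotone operator on subsets of $\N$ such that the relation $n\in O(Y)$ is $\Pi^1_1$ (for instance, arithmetical). Put $Y_0=\emptyset$ and $Y_{\alpha+1}=O(Y_\alpha)$, and take unions at limit ordinals. Then $Y_{\CK}=Y_{\CK+1}$.

\begin{theorem}\label{fp}
The lower central series of a finitely presented group has length at most $\CK$. There is a finitely presented group for which it has length exactly $\CK$.
\end{theorem}
\begin{proof}
Let $G$ be finitely presented, and number the words in its generators. For a set $Y$ of words, let $O(Y)$ consist of the words which are not equal in $G$ to a product of commutators $[u,v]^{\pm1}$ with $u\notin Y$. This operator is monotone and arithmetical, and $Y_\alpha$ is the set of words representing elements outside $\gamma_{1+\alpha}(G)$. Spector's theorem gives the upper bound.

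\medskip

For the second statement, identify $\N$ computably with the set of pairs $(k,\sigma)$, where $k\in\N$ and $\sigma$ is a finite sequence of natural numbers. Suppose that $\sigma'$ is $\sigma$ followed by one more term, and that the $k$-th partial computable function takes the value $1$ at $\sigma'$. We then put $\theta(k,\sigma')=(k,\sigma)$. In all other cases $\theta$ is undefined. Let $S$ and $E$ be given by Proposition~\ref{monoid} and Lemma~\ref{steinberg}.

Let $U$ be a computable well-founded tree, and let $k$ be an index for its characteristic function. For $\sigma\in U$, the preimages of $(k,\sigma)$ under $\theta$ are exactly the pairs $(k,\sigma')$ with $\sigma'$ a child of $\sigma$ in $U$. By induction on the rank, Proposition~\ref{monoid}(1) gives $z_{(k,\sigma)}\in S_{1+\rk(\sigma)}$, and Proposition~\ref{monoid}(2) gives $z_{(k,\sigma)}\notin S_\infty$.

Applying Lemma~\ref{steinberg} to the root, we find an element of $\gamma_{1+\rk(U)}(E)$ which lies outside some later term of the series. So the length for $E$ exceeds $\rk(U)$. As $U$ was arbitrary, it is at least $\CK$.
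\end{proof}

\begin{corollary}
There is a hyperbolic group whose lower central series has length $\CK$.
\end{corollary}
\begin{proof}
Belegradek and Osin \cite{BO} show that, for any finitely presented group $E$ and any non-elementary hyperbolic group $L$, there is a hyperbolic group $G$ with a normal subgroup $K$ such that $G/K\cong E$ and $K$ is a quotient of $L$. Take $E$ as above and $L=A_5*A_5$. Then $K$ is perfect, so it lies in every $\gamma_\alpha(G)$. Hence $\gamma_\alpha(G)/K=\gamma_\alpha(E)$ for all $\alpha$.
\end{proof}

\section*{Appendix}

It remains to construct the monoid of Proposition~\ref{monoid}. We use Post's simulation of a Turing machine by string rewriting \cite{Po}, modified so that a word which has lost one of its end markers cannot grow indefinitely.

\begin{proof}[Proof of Proposition \ref{monoid}]
The generators are end markers $\lm$ and $\rmk$, a letter $\tau$, finitely many tape letters including a letter $\bullet$, and finitely many states including $q_0$ and $q_1$. A \emph{configuration} is a word $\lm vqv'\rmk\tau^k$, where $v$ and $v'$ are words in the tape letters, $q$ is a state and $k\geq0$. Put $z_i=\lm\bullet^iq_0\rmk$.

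Take a deterministic one-tape machine which adds or removes tape cells only at the right end, and which behaves as follows when started in state $q_1$ at that end. If the tape reads $\bullet^i$ and $\theta(i)$ is defined, it stops at the right end in state $q_0$, with $\bullet^{\theta(i)}$ on the tape. Otherwise it never enters $q_0$. Write its instructions as rules of the forms
\[ qy\to y'q',\quad yq\to q'y',\quad \lm q\to\lm q',\quad q\rmk\to q'\rmk,\quad q\rmk\to yq'\rmk,\quad yq\rmk\to q'\rmk,\]
where $y,y'$ are tape letters and $q\neq q_0$. Add the rule $q_0\rmk\tau\to q_1\rmk$.

\medskip

We now make the head visit the left end after each change of length. If a rule shortens a word by $\delta=\pm1$ and ends in state $q$, let it end in a new state $q^{\delta}$ instead. With one more new state $\bar q$, add the rules
\[ yq^\delta\to q^\delta y,\qquad \lm q^\delta\to\lm\bar q,\qquad \bar qy\to y\bar q,\qquad \bar q\rmk\to q\rmk \]
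for all tape letters $y$. This does not change what the machine computes. At most one rule applies to any configuration, and none applies to $z_j$. For a word $v$ in the tape letters,
\begin{equation}\label{run}
\lm vq_0\rmk\tau \mbox{ rewrites to } z_j\quad\Leftrightarrow\quad v=\bullet^i\mbox{ for some $i$ with }\theta(i)=j.
\end{equation}
Let $S$ be the monoid with these rules as defining relations. Then (1) follows from \eqref{run}.

\medskip

To prove (2), note that $S_\infty$ is an ideal with $S_\infty=S_1S_\infty\cup S_\infty S_1$. So every element of $S_\infty$ is represented by a word which still represents an element of $S_\infty$ after its first or its last letter is deleted.

We first show that a word representing an element of $S_\infty$ must contain both markers. Each marker occurs on both sides of a rule or on neither. The rules without $\rmk$ preserve length. So all words equivalent to a word without $\rmk$ have the same length as that word, and contain no $\rmk$. A shortest word without $\rmk$ representing an element of $S_\infty$ would then contradict the previous paragraph. For $\lm$ we argue in the same way, with weight in place of length. Give $q^\delta$ weight $2+\delta$, every other state weight $2$, and all remaining letters weight $1$. These weights are positive, and the rules without $\lm$ preserve the total weight.

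Now let $z_j\in S_\infty$. Choose a word $u$ representing $z_j$ from which an end letter can be deleted as above. Rules applied in either direction take configurations to configurations, so $u$ is a configuration. The deleted letter cannot be a marker. Hence $u=u'\tau$, where $u'$ represents an element of $S_\infty$.

By determinism, the set of configurations which rewrite to $z_j$ is closed under applying rules in either direction. So $u$ rewrites to $z_j$. Just before the last $\tau$ is consumed, the configuration has the form $\lm vq_0\rmk\tau$. By \eqref{run}, it equals $z_i\tau$ for some $i$ with $\theta(i)=j$. The earlier steps do not involve this last $\tau$, so they rewrite $u'$ to $z_i$. Thus $z_i\in S_\infty$.
\end{proof}

\end{document}
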